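\documentclass[12pt,leqno]{amsart}
\usepackage{a4,amssymb,amsthm,amsmath,enumerate,hyperref}

\newcommand{\qq}{\mathbb Q}
\newcommand{\nat}{\mathbb N}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\Nm}{\mathsf N}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\trdeg}{\mathsf{trdeg}}
\newcommand{\Spec}{\mathsf{Spec}}
\newcommand{\sums}[1]{\mathsf{\Sigma}{#1}^2}
\newcommand{\sos}[2]{\mathsf{\Sigma}_{#1}{#2}^2}
\newcommand{\ps}[1]{(\!(#1)\!)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
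\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{qu}[equation]{Question}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title[Pythagoras numbers of extensions of power series fields]
{Pythagoras numbers of finite extensions of power series fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a field over which all function fields in $d$ variables have Pythagoras number at most $2^n$. For $2^n\geq 4d$, the upper bound $2^n+1$ is established for the Pythagoras number of all finite extensions of $K\ps{t_1}\dots\ps{t_r}\ps{X_0,\dots,X_d}$. The case $d=1$ is due to Becher and Zaninelli. For $K=\rr$ one obtains the bound $2^d+1$ for all $d$, which answers their question, and also the linear bound $4d+2$. The main tool is a local-global principle for sums of $2^n$ squares over henselian local domains of arbitrary dimension.

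\medskip\noindent
{\sc Classification (MSC 2020):} 11E25, 12D15, 13J15
\end{abstract}

\maketitle

\section{Introduction}

In 1967, A.~Pfister \cite[Theorem 1]{Pfi67} showed that $2^d$ squares suffice to write any sum of squares in a field of transcendence degree $d$ over $\rr$. This article deals with the local counterpart of this theorem, in which finite extensions of a field of power series in $d+1$ variables take the place of function fields in $d$ variables.

For a field $F$, let $\sos kF$ be the set of sums of $k$ squares in $F$ and $\sums F$ the union of these sets. The \emph{Pythagoras number} $p(F)$ is the least $k$ with $\sos kF=\sums F$, and the \emph{level} $s(F)$ is the least $k$ with $-1\in\sos kF$; either may be $\infty$. One calls $F$ \emph{real} if $s(F)=\infty$. Otherwise $s(F)$ is a power of $2$ and $s(F)\leq p(F)\leq s(F)+1$.

M.D.~Choi, Z.D.~Dai, T.Y.~Lam and B.~Reznick \cite{CDLR82} conjectured the inequality $p(\rr\ps{X_0,\dots,X_d})\leq 2^d$ and proved it for $d\leq 1$. Y.~Hu \cite{Hu15} settled the case $d=2$, and O.~Benoist \cite{Ben20} the general case. For a finite extension $F$ of this field, \cite[Theorem 0.2]{Ben20} gives $p(F)\leq 2^d+1$ if $F$ is nonreal, but only $p(F)\leq 2^{d+1}-1$ if $F$ is real. Over another field of coefficients $K$, the bounds in \cite{Ben20} depend on the cohomological dimension of $K(\sqrt{-1})$.

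For $d=1$ more is known, because the local-global principles from \cite{CTPS12}, \cite{HHK15} and \cite{Meh19} are available; see \cite{BGVG14}, \cite{Hu15} and \cite{BDGMZ}. K.J.~Becher and M.~Zaninelli \cite[Theorem 1.2]{BZ} proved that, if $p(E)\leq 2^n$ for all finite extensions $E/K(X)$, then $p(F)\leq 2^n+1$ for all finite extensions $F$ of $K\ps{t_1}\dots\ps{t_r}\ps{X_0,X_1}$. They asked in \cite[Question 1.1]{BZ} whether $2^d+1$ is a bound for all finite extensions of $\rr\ps{X_0,\dots,X_d}$. We extend their theorem to any number of variables.

\begin{thm}[Corollary~\ref{C:final}]\label{T:A}
Let $d,n\in\nat^+$ and let $K$ be a field with $p(E)\leq 2^n$ for all finite extensions $E/K(X_1,\dots,X_d)$. Assume that $2^n\geq 4d$, or that $2^n\geq 4d-4$ and $p(K(X))=2$. Then $p(F)\leq 2^n+1$ for every $r\in\nat$ and every finite extension $F$ of $K\ps{t_1}\dots\ps{t_r}\ps{X_0,\dots,X_d}$.
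\end{thm}

The conclusion is trivial for nonreal $K$, so let $K$ be real. For $d=1$ the second hypothesis follows from the first, and one has the theorem from \cite{BZ}. For general $d$ we have not been able to remove it. The first hypothesis forces $2^n>d$, by \cite[Theorem 2]{Cas64}, so for each $d$ at most two values of $n$ are left out. In those cases, increasing $n$ still gives $p(F)\leq 8d$. For $K=\rr$ the theorem applies with $n=d$, which answers the question from \cite{BZ}. In this case we also obtain a linear bound.

\begin{thm}[Example~\ref{E:final} and Corollary~\ref{C:linear}]\label{T:B}
Let $d\in\nat^+$, $r\in\nat$ and let $F$ be a finite extension of $\rr\ps{t_1}\dots\ps{t_r}\ps{X_0,\dots,X_d}$. Then
$$p(F)\leq \min\{2^d+1,\,4d+2\}\,.$$
\end{thm}

For $d=2$ the bound $5$ is attained, by \cite[Proposition 2.6]{Ben20} and \cite{CEP71}. For large $d$ the order of growth is correct, since $p(\rr\ps{X_0,\dots,X_d})\geq p(\rr(X_1,\dots,X_d))>d$. We do not claim that the factor $4$ is optimal.

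Theorem~\ref{T:A} rests on a local-global principle for sums of $2^n$ squares in arbitrary dimension (Theorem~\ref{T:lgp}), which is proved in two steps. In Section~\ref{S:units} we show that an element which is close to $1$ at all relevant valuations is a sum of $2d$ squares. There, Scharlau's norm principle removes one variable at the cost of two squares. In Section~\ref{S:lgp} we patch local representations to a global approximate one. Section~\ref{S:ps} combines the local-global principle with the method of $n$-effective fields from \cite{BZ}. Section~\ref{S:real} gives the linear bound, by an archimedean variant of Section~\ref{S:units}.
\smallskip

We close this section with some conventions. We use \cite{Lam05} for quadratic forms and \cite{EP05} for valuations. Equivalent valuations are identified, and the trivial one is allowed. For a valuation $v$ on $F$, we write $\OO_v$, $\mfm_v$, $Fv$, $vF$ and $F^v$ for its ring, maximal ideal, residue field, value group and henselisation. It \emph{dominates} a local subring $(A,\mfm)$ of $F$ if $A\subseteq\OO_v$ and $\mfm\subseteq\mfm_v$. The set of all valuations on $F$ is compact in the \emph{patch topology}, generated by the sets $\{v\mid v(x)\geq 0\}$ and their complements.

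We have $\sos 2F\cdot\sos{2k}F\subseteq\sos{2k}F$. By results of Pfister, $\sos{2^n}F\setminus\{0\}$ is a group, and $\sos kF\cdot\sos lF\subseteq\sos{k+l-1}F$ for $k,l\in\nat^+$. (The latter follows from the former by induction, splitting the longer sum at a power of $2$.) Finally, in characteristic $0$, we have by \cite[Satz 2]{Pfi67} that
\begin{equation}\label{E:Pf}
p(K(X))\leq 2^n\iff s(L)<2^n\mbox{ for all nonreal finite extensions }L/K.
\end{equation}

\section{Units close to one}\label{S:units}

In this section and the next, let $A$ be a noetherian henselian local domain which contains $\qq$ and is not a field. Let $\mfm$ be its maximal ideal, $\kappa=A/\mfm$, and let $F$ be a field containing $A$. We write $\rk(F/A)$ for the supremum of the rational ranks of the valuations on $F$ that dominate $A$. For such a valuation $v$, Abhyankar's inequality \cite[Theorem 1]{Abh56}, together with \cite[Theorem 3.4.3]{EP05}, gives
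\begin{equation}\label{E:Abh}
\dim_\qq(vF\otimes\qq)+\trdeg(Fv/\kappa)\leq\dim A+\trdeg(F/A)\,.
\end{equation}

Our first lemma holds over any field $F$ of characteristic different from $2$.

\begin{lem}\label{L:norm}
Let $k\in\{1,2\}$, $u,g\in F^\times$, and let $M$ be a finite commutative $F$-algebra. If $u$ is a sum of $k$ squares in every residue field of $M$ and $-g\in\Nm_{M/F}(M)$, then $u\in\sos kF+g\cdot\sos kF$.
\end{lem}

\begin{proof}
The Pfister form $k\times\la1,-u\ra$ is hyperbolic over every residue field of $M$, and $-g$ is a product of norms from these fields. By Scharlau's norm principle \cite[Theorem VII.4.3]{Lam05}, $-g$ is a similarity factor of this form. Hence $k\times\la 1,g\ra\otimes\la1,-u\ra$ is hyperbolic, so $k\times\la1,g\ra$ represents $u$.
\end{proof}

We need the following form of proper base change, due to O.~Gabber \cite{Gab94}. If $(S,I)$ is a henselian pair and $C$ is a proper $S$-scheme, then the cohomology of a torsion \'etale sheaf on $C$ is not changed by restriction to $C\otimes_SS/I$.

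\begin{prop}\label{P:chain}
Let $d\in\nat^+$, $y_1,\dots,y_d\in F$ and $u\in F^\times$. Assume that $v(u-1)>0$ for every valuation $v$ on $F$ which dominates $A$ and satisfies $v(1+y_j^2)\leq 0$ for $1\leq j\leq d$. Then $u\in\sos{2d}F$.
\end{prop}

\begin{proof}
We may assume that $-1\notin F^2$, and we use induction on $d$. Let $R\subseteq F$ be the $A$-algebra generated by the elements $(1+y_j^2)^{-1}$ with $j<d$, and let $S$ be its henselisation along $\mfm R$. Let $C$ be the closure of the point $(y_d,u)$ in $\pp^1_R\times_R\pp^1_R$, and let $C_0$ be the reduced subscheme of $C$ given by $\mfm$. Every point of $C_0$ is the centre of a valuation on $F$, so at this point $u=1$ or $y_d^2=-1$.

Let $Z\subseteq C$ be the closed set where $u\in\{0,\infty\}$ or $y_d^2=-1$, and let $\iota:U\to C$ be its open complement. Then $-1$ is a square on the reduced scheme $Z\cap C_0$, and $u=1$ on $U\cap C_0$. By Gabber's theorem, the class $(-1)$ vanishes in $H^1(Z_S,\zz/2)$, so it lifts to $H^1(C_S,\iota_!\zz/2)$. The cup product of such a lift with $(u)\in H^1(U_S,\zz/2)$ lies in $H^2(C_S,\iota_!\zz/2)$. It restricts to zero on $C_0$, and hence it is zero, by the same theorem. In particular $(-1)\cup(u)=0$ in $H^2(U_S,\zz/2)$.

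If $d=1$, then $S=R=A$, and we get that $u\in\sos2F$. Let now $d\geq 2$. The class $(-1)\cup(u)$ already vanishes on $U_{R'}$ for some \'etale $R$-algebra $R'$ with $R'/\mfm R'=R/\mfm R$. Thus $u$ is a sum of two squares in each residue field of the finite \'etale $F$-algebra $M=F\otimes_RR'$.

By Zariski's Main Theorem \cite[Tag 00QB]{Sta}, $\Spec R'$ is open in $\Spec B$ for some finite $R$-subalgebra $B\subseteq R'$. Then $B/\mfm B=R'/\mfm R'\times B'$ for some ring $B'$. Choose $\xi\in B$ with residue $(-1,1)$ and set $g=-\Nm_{M/F}(\xi)$. Adding to $\xi$ an element of the infinite set $\mfm$, we achieve that $g\neq 0$.

Consider a valuation $v$ on an algebraic closure $\overline F$ of $F$ which dominates $A$ and satisfies $R\subseteq\OO_v$. We have $-g=\prod_\varphi\varphi(\xi)$, where $\varphi$ runs over the $R$-homomorphisms $R'\to\overline F$. Each $\varphi$ maps $B$ into $\OO_v$. As $\OO_v$ is henselian and $R'/\mfm R'=R/\mfm R$, exactly one of them maps $R'$ into $\OO_v$. For this one $\varphi(\xi)\equiv-1$, and for all others $\varphi(\xi)\equiv 1$ modulo $\mfm_v$. Hence $v(g-1)>0$. By the induction hypothesis $g\in\sos{2d-2}F$, and Lemma~\ref{L:norm} yields that $u\in\sos{2d}F$.
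\end{proof}

The next proof reduces the number of elements $y_j$ that are needed. It is modelled on Noether normalisation and on E.~Bishop's reduction of the number of inequalities defining an analytic polyhedron \cite{Bis61}.

\begin{thm}\label{T:units}
Let $d\in\nat^+$ with $\rk(F/A)\leq d+1$. Let $u\in F^\times$ be such that $v(u-1)>0$ for every valuation $v$ on $F$ dominating $A$ with $s(Fv)>1$. Then $u\in\sos{2d}F$.
\end{thm}

\begin{proof}
We may assume that $i=\sqrt{-1}\notin F$. Let $T=\{z\in F(i)\mid z\bar z=1\}$, and let $\Omega$ be the compact set of valuations on $F(i)$ dominating $A$. The elements of $T\setminus\{1\}$ are the quotients $z=(y+i)/(y-i)$ with $y\in F$, and for $v\in\Omega$ we have $v(z)=0$ if and only if $v(1+y^2)\leq 0$. By the hypothesis and compactness, there are $z_1,\dots,z_r\in T$ such that, for all $v\in\Omega$,
\begin{equation}\label{E:polyhedron}
v(z_1)=\dots=v(z_r)=0\quad\Longrightarrow\quad v(u-1)>0\,.
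\end{equation}
If $r\leq d$, then Proposition~\ref{P:chain} applies. Suppose that $r>d$. It suffices to lower $r$ by one, at the cost of multiplying $u$ by a nonzero sum of two squares.

Fix $\tau\in\mfm\setminus\{0\}$. For $v\in\Omega$ set $\gamma_v=\max_j|v(z_j)|$. The sets
$$\Omega'=\{v\in\Omega\mid\gamma_v>0\},\quad
\Omega''=\{v\in\Omega'\mid\max\{v(\tau),|v(u)|\}>k\gamma_v\mbox{ for all }k\in\nat\}$$
are compact. For $v\in\Omega'$, comparing $v(z_j)$ with the rational multiples of $\gamma_v$ defines a real number $\lambda_j(v)\in[-1,1]$. This gives a continuous map $\lambda$ from $\Omega'$ to the boundary of $[-1,1]^r$. For $v\in\Omega''$, the convex subgroup generated by $\gamma_v$ is proper, so its rational rank is at most $d<r$, and the coordinates of $\lambda(v)$ are linearly dependent over $\qq$. Hence the compact set $\pm\lambda(\Omega'')$ is not the whole boundary, so it misses a rational point. After a monomial change of $z_1,\dots,z_r$ by a matrix in $\mathsf{GL}_r(\zz)$, which preserves \eqref{E:polyhedron}, $\Omega'$ and $\Omega''$, we may therefore assume that $\Omega''$ is disjoint from
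$$\Omega_0=\{v\in\Omega'\mid v(z_1)=\dots=v(z_{r-1})=0\}\,.$$
By compactness there is $k\in\nat$ with $v(\tau),|v(u)|\leq k|v(z_r)|$ for all $v\in\Omega_0$. Set
$$h=\tau z_r^{-2k-1}\quad\mbox{ and }\quad x=\frac{1+h/u}{1+h}\,.$$
Multiplying $\tau$ by a suitable nonzero integer, we ensure that $x\in F(i)^\times$.

Let $v\in\Omega$ with $v(z_1)=\dots=v(z_{r-1})=0$. We compute modulo $\mfm_v$. If $v(z_r)=0$, then $u\equiv x\equiv\bar x\equiv1$. If $v(z_r)>0$, then $h^{-1}$, $u/h$, $\bar h$ and $\bar h/u$ lie in $\mfm_v$, so $ux\equiv\bar x\equiv1$. If $v(z_r)<0$, then likewise $x\equiv u\bar x\equiv1$. Hence \eqref{E:polyhedron} holds for $ux\bar x$ and $z_1,\dots,z_{r-1}$.
\end{proof}

\section{A local-global principle}\label{S:lgp}

Let $d\in\nat$ with $\rk(F/A)\leq d+1$, and let $m\geq2$ be a power of $2$. We assume that $-1\notin F^2$; otherwise Proposition~\ref{P:unram} and Theorem~\ref{T:lgp} are trivial.

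Let $W$ be the set of valuations $w$ on $F$ with $A\subseteq\OO_w$ and $s(Fw)>1$. It is stable under coarsening, and $w(x^2+y^2)=2\min\{w(x),w(y)\}$ for $w\in W$ and $x,y\in F$. Applying the operation $(x,y)\mapsto x^2+y^2$ successively to finitely many generators of $\mfm$, we find $\tau\in\mfm\setminus\{0\}$ such that $w\in W$ dominates $A$ if and only if $w(\tau)>0$. We set
$$V=\{v\in W\mid v(\tau)>0\}\quad\mbox{ and }\quad\HH=\bigcap_{w\in W\setminus V}\OO_w\,.$$
The ring $\HH$ contains $A[\tau^{-1}]$, and $(\HH+x\HH)^2=(1+x^2)\HH$ for all $x\in F$. As observed by A.~Dress \cite{Dre65}, this makes $\HH$ a Pr\"ufer domain with fraction field $F$. Its localisations at prime ideals are the rings $\OO_w$ with $w\in W\setminus V$.

A \emph{lattice} in a regular quadratic space over $F$ is a finitely generated $\HH$-submodule $\Lambda$ that spans the space. It is projective, because $\HH$ is Pr\"ufer. Writing $\Lambda^\#$ for the dual lattice, we call $\Lambda$ \emph{integral} if $\Lambda\subseteq\Lambda^\#$ and \emph{unimodular} if $\Lambda=\Lambda^\#$.

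\begin{lem}\label{L:lattice}
Let $f\in F^\times$ be such that $s(Fw)<m$ for all $w\in W\setminus V$ with $w(f)\notin 2wF$. Then $m\times\la f\ra$ has a unimodular lattice.
\end{lem}

\begin{proof}
Let $w\in W\setminus V$. We claim that $w(f)=w(a)$ for some $a\in\sos mF$. We may assume that $w(f)\notin2wF$. As $w$ has finite rank, it has a coarsest coarsening $w_1$ with $w_1(f)\notin2w_1F$. Let $w_0$ be the next coarser one. After multiplying $f$ by a square, $w_0(f)=0$. Since $s(Fw_1)<m$, the form $m\times\la1\ra$ is universal over the completion of $Fw_0$ at the rank-one valuation induced by $w_1$. By density, there is $a\in\sos mF$ with $a/f\in1+\mfm_{w_1}\subseteq\OO_w^\times$. This proves the claim.

As $m\times\la f\ra\simeq m\times\la f/a\ra$, clearing denominators gives, for each prime of $\HH$, an integral lattice which is unimodular in a neighbourhood of that prime. Given integral lattices $\Lambda$ and $\Lambda'$, the module $\Lambda''=\Lambda+(\Lambda'\cap\Lambda^\#)$ is again an integral lattice. Where $\Lambda$ is unimodular, it equals $\Lambda$. Where $\Lambda'$ is unimodular, its dual is $\Lambda^\#\cap(\Lambda'+\Lambda)=\Lambda''$. So $\Lambda''$ is unimodular wherever $\Lambda$ or $\Lambda'$ is, and we conclude by the quasi-compactness of $\Spec\HH$.
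\end{proof}

We now introduce a space of absolute values in the manner of V.~Berkovich \cite{Ber90}. For $v\in V$ and $x\in F$, set
$$|x|_v=\inf\{2^{-k/l}\mid k\in\zz,\ l\in\nat^+,\ l\,v(x)\geq k\,v(\tau)\}\in[0,\infty]\,.$$
This defines a continuous map from the compact set $V$ to $[0,\infty]^F$. Its image $\BB$ is a compact Hausdorff space. For $b\in\BB$, the set $\OO_b=\{x\mid|x|_b<\infty\}$ is a valuation ring containing $\HH$. We write $\delta(b)$ for its rank and $F_b$ for the completion of its residue field with respect to $|\cdot|_b$. The set $\{x\mid|x|_b\leq1\}$ is the ring of a valuation $v_b\in V$ of rank $\delta(b)+1$, and $Fv_b$ is the residue field of $F_b$. Counting rational ranks, we see that $\delta(b)\leq d$, and that $\delta(b)<d$ if some $|x|_b$ is an irrational power of $2$. The image of $\HH$ is dense in $F_b$, since $x/(1+\tau^{2k}x^2)\in\HH$ tends to $x$ for $x\in\OO_b$.

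Let $\Lambda$ be a direct summand of $\HH^l$, and give $\Lambda\otimes F_b$ the maximum norm. A \emph{section of $\Lambda$} over a closed set $Z\subseteq\BB$ is a family $x=(x_b)_{b\in Z}$ with $x_b\in\Lambda\otimes F_b$ such that, for every $b\in Z$ and $\varepsilon>0$, some $y\in\Lambda$ satisfies $|x-y|<\varepsilon$ in a neighbourhood of $b$ in $Z$. Then $|x|$ is continuous. Sections are stable under uniform limits and can be glued along finite closed coverings. The sections of $\HH$ over $Z$ form a ring, in which the nowhere vanishing elements are invertible. By the binomial series, $1+x$ is a square in this ring whenever $|x|<1$.

\begin{lem}\label{L:Tietze}
Let $x$ be a section of $\Lambda$ over $Z$ with $|x|<\eta$. Then $x$ is a uniform limit of elements of $\Lambda$, and it extends to a section over $\BB$ with $|x|<\eta$.
\end{lem}

\begin{proof}
Let $Z_0,Z_1\subseteq\BB$ be disjoint closed sets. There exists $t\in F^\times$ with $|t|>1$ on $Z_0$ and $|t|<1$ on $Z_1$. Indeed, for two points one can take $t=y^k\tau^l$ with suitable $k,l\in\zz$, where $|y|$ differs at these points. The general case follows by compactness, as $|t_1^2+t_2^2|=\max_j|t_j|^2$ and $|(t_1^{-2}+t_2^{-2})^{-1}|=\min_j|t_j|^2$. The elements $(1+t^{2k})^{-1}\in\HH$ are bounded by $1$ on $\BB$, and they tend uniformly to $0$ on $Z_0$ and to $1$ on $Z_1$.

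Let $0<\varepsilon<\eta$. Cover $Z$ by finitely many closed sets $Z_j$ having open neighbourhoods $U_j$ for which there are $y_j\in\Lambda$ with $|x-y_j|<\varepsilon$ on $U_j\cap Z$ and $|y_j|<\eta$ on $U_j$. Choose $\chi_j\in\HH$ with $|\chi_j|\leq1$, sufficiently close to $1$ on $Z_j$ and to $0$ outside $U_j$. Then $y=\sum_j\chi_jy_j\prod_{l<j}(1-\chi_l)$ satisfies $|x-y|<\varepsilon$ on $Z$ and $|y|<\eta$ on $\BB$. Repeating this with $x-y$, we write $x$ as a series that converges uniformly on $\BB$.
\end{proof}

\begin{lem}\label{L:genpos}
Let $e\in\nat^+$ with $\delta<e$ on $Z$, let $x$ be a section of $\HH^e$ over $Z$ and $\eta>0$. There is a section $c$ of $\HH^e$ over $\BB$ with $|c|<\eta$ such that $x-c$ vanishes nowhere on $Z$.
\end{lem}

\begin{proof}
By Lemma~\ref{L:Tietze}, we may assume that $x=(x_1,\dots,x_e)\in\HH^e$. Set $x_0=\tau$. Suppose that $c=(\tau^k,\tau^{k^2},\dots,\tau^{k^e})$ fails for all large $k$. Then $x_1,\dots,x_e\neq0$, and for every $k$ there is $v\in V$ over $Z$ with $v(x_j)\geq k\,v(x_{j-1})$ for $1\leq j\leq e$. By compactness, one $v$ works for all $k$. Its image $b\in Z$ has $\delta(b)\geq e$, a contradiction.
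\end{proof}

\begin{prop}\label{P:patch}
Assume that $m>d$. Let $\Lambda$ be a unimodular lattice for a form $q$ such that $q\simeq m\times\la1\ra$ on $\Lambda\otimes F_b$ for all $b\in\BB$. Assume that $\delta(b)<m/2$ whenever $s(F_b)<m$. Then there is $x\in\Lambda$ with $|q(x)-1|<1$ on $\BB$.
\end{prop}

\begin{proof}
Call a section $x$ with $q(x)=1$ a \emph{solution}. By Lemma~\ref{L:Tietze}, it suffices to find a solution over $\BB$.

Let $b\in\BB$. The space $\Lambda\otimes F_b$ has an orthonormal basis, and also a hyperbolic one if $s(F_b)<m$. Approximate such a basis, with Gram matrix $G_0$, by elements of $\Lambda$, with Gram matrix $G$. Near $b$ we can correct them by the binomial series for $(G_0^{-1}G)^{-1/2}$. So a basis of the same kind exists over a closed neighbourhood of $b$. In particular, $\BB_0=\{b\in\BB\mid s(F_b)\geq m\}$ is closed.

We first find a solution over $\BB_0$. By the proof of Lemma~\ref{L:Tietze}, $\BB_0$ is a finite union of sets $U=\{b\in\BB_0\mid|t|_b\leq\rho\}$ over which $\Lambda$ has an orthonormal basis, where $t\in F$ and $\rho$ is an irrational power of $2$. Given a solution $x$ over a closed set $Z\subseteq\BB_0$, we construct one over $Z\cup U$. We may remove from $Z$ the points where $|t|<\rho$. Then $\delta<d\leq m-1$ on $Z\cap U$. There we write $x=(x_1,x')$ in coordinates. By Lemma~\ref{L:genpos}, there is a section $c$ of $\HH^{m-1}$ with $|c|<1$ such that $x'-c$ vanishes nowhere on $Z\cap U$. Then $y=(\sqrt{1-c\cdot c},\,c)$ is a solution over $U$ which differs from $x$ at each point of $Z\cap U$. Since $q$ is anisotropic at all points of $U$, the inverse stereographic projection
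$$z\mapsto\frac{2z+(q(z)-1)y}{q(z)+1}$$
is a bijection, over any closed subset of $U$, from the sections orthogonal to $y$ onto the solutions that differ from $y$ everywhere. Sections orthogonal to $y$ extend from $Z\cap U$ to $U$, by Lemma~\ref{L:Tietze} and orthogonal projection. Hence $x$ extends to a solution over $Z\cup U$.

Extending a solution over $\BB_0$ by Lemma~\ref{L:Tietze} and dividing it by $\sqrt{q(x)}$, we get a solution over a closed neighbourhood of $\BB_0$. The rest of $\BB$ is covered by finitely many closed sets $U$ over which $\Lambda$ has a hyperbolic basis. It remains to extend a solution from a closed subset $Z$ of such a set $U$ to $U$. In coordinates, it is a pair of sections $y,z$ of $\HH^{m/2}$ with $y\cdot z=1$. Extend $y$ and $z$ to $U$. Then $y$ has no zero on a closed neighbourhood $Z'$ of $Z$ in $U$. By Lemma~\ref{L:Tietze}, there is a section $\chi$ of $\HH$ which is $0$ on $Z$ and $1$ on $U\setminus Z'$. As $\delta<m/2$ on $U$, Lemma~\ref{L:genpos} gives arbitrarily small $c$ such that $y-c$ has no zero on $U$. Replacing $y$ by $y-\chi c$, we may thus assume that $y$ has no zero on $U$. Applying the operation $(a,a')\mapsto a^2+a'^2$ successively to the coordinates of $y$ gives a nowhere vanishing section in the ideal they generate. So $y\cdot y^*=1$ for some section $y^*$, and $(y,\,z+(1-y\cdot z)y^*)$ is the desired extension.
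\end{proof}

\begin{prop}\label{P:unram}
Assume that $m>2d$, or that $m\geq2d$ and $p(\kappa(X))=2$. Let $f$ be as in Lemma~\ref{L:lattice}. If $f$ is a sum of $m$ squares in $F^v$ for all $v\in V$, then $f\in\sos mF$.
\end{prop}

\begin{proof}
If $V=\emptyset$, then Theorem~\ref{T:units} applies to $f$, with $m/2$ in place of $d$. Assume that $V\neq\emptyset$. Let $\Lambda$ be a unimodular lattice for $q=m\times\la f\ra$, and let $b\in\BB$. Choose a henselian extension $F'$ of the valued field $(F,\OO_b)$ with residue field $F_b$. Composing its valuation with that of $F_b$ gives a henselian extension of $v_b$. Hence $q\simeq m\times\la1\ra$ over $F'$, and by comparing residue forms we obtain that $q\simeq m\times\la1\ra$ on $\Lambda\otimes F_b$.

Suppose that $s(F_b)<m$. If $m>2d$, then $\delta(b)\leq d<m/2$. Otherwise $p(\kappa(X))=2$. As $1<s(Fv_b)<\infty$, the extension $Fv_b/\kappa$ is then transcendental, by \eqref{E:Pf}. So $v_b$ has a proper refinement that dominates $A$, and $\delta(b)\leq d-1<m/2$.

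Proposition~\ref{P:patch} now yields $a\in\sos mF$ with $v(af-1)>0$ for all $v\in V$. By Theorem~\ref{T:units} we have $af\in\sos mF$, and hence $f\in\sos mF$.
\end{proof}

For $d\geq1$ and $n\geq2$, we consider the following condition on a field $K$:
\begin{equation}\label{E:cond}
2^n\geq4d,\qquad\mbox{or}\qquad 2^n\geq4d-4\ \mbox{ and }\ p(K(X))=2\,.
\end{equation}

\begin{thm}\label{T:lgp}
Let $d\geq 1$ and $n\geq2$, and assume that $\kappa$ satisfies \eqref{E:cond}.
\begin{enumerate}[$(a)$]
\item If $\rk(F/A)\leq d$ and $s(Fv)<2^n$ for all valuations $v$ dominating $A$, then $s(F)<2^n$.
\item If $\rk(F/A)\leq d+1$ and $f\in F^\times$ is a sum of $2^n$ squares in $F^v$ for all valuations $v$ dominating $A$, then $f\in\sos{2^n}F$.
\end{enumerate}
\end{thm}

\begin{proof}
$(a)$ Apply Proposition~\ref{P:unram} to $f=-1$ and $m=2^{n-1}$, with $d-1$ in place of~$d$.

$(b)$ Let $w\in W\setminus V$ with $w(f)\notin2wF$. The image $A'$ of $A$ in $Fw$ is not a field, and $\rk(Fw/A')\leq d$ because $w$ is nontrivial. Composing $w$ with any valuation on $Fw$ that dominates $A'$, we get a valuation $v$ dominating $A$ with $v(f)\notin2vF$. The hypothesis on $f$ then forces $s(Fv)<2^n$. Hence $s(Fw)<2^n$, by $(a)$. As \eqref{E:cond} implies that $2^n\geq2d$, Proposition~\ref{P:unram} applies with $m=2^n$.
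\end{proof}

\section{Power series fields}\label{S:ps}

Let $d\geq1$ and $n\geq2$. Following \cite[Section 3]{BZ}, a field $F$ is \emph{$n$-effective} if it is the fraction field of a semilocal B\'ezout domain $R$ such that $R^\times\cap\sums F\subseteq\sos{2^n}F$ and the residue fields at the maximal ideals of $R$ have level $2^n$. We quote from \cite[(3.3)--(3.5), (3.8), (3.9)]{BZ} the properties that we need.

\begin{prop}[Becher--Zaninelli]\label{P:BZ}
Let $F$ be a field of characteristic $0$.
\begin{enumerate}[$(a)$]
\item If $s(F)=p(F)=2^n$, then $F$ is $n$-effective.
\item If $F$ is $n$-effective, then $p(F)\leq2^n+1$.
\item Let $V$ be a nonempty finite set of valuations on $F$ with value group $\zz$ and $n$-effective residue field. Assume that $\sos{2^n}F$ contains each element of $\sums F$ which is a sum of $2^n$ squares in $F^v$ for all $v\in V$. Then $F$ is $n$-effective.
\end{enumerate}
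\end{prop}

(In \cite{BZ}, completions are used in $(c)$, which makes no difference.) We adapt the induction from \cite[Section 4]{BZ} to $d$ variables. Call a field $K$ of characteristic $0$ an \emph{$(n,d)$-field} if it satisfies \eqref{E:cond} and the following conditions:
\begin{enumerate}[$(i)$]
\item $s(E)<2^n$ for every nonreal extension $E/K$ with $\trdeg(E/K)<d$;
\item every finite extension $E/K(X_1,\dots,X_d)$ with $p(E)>2^n$ is $n$-effective.
\end{enumerate}

\begin{thm}\label{T:effective}
Let $A$ be an excellent henselian local domain of positive dimension whose residue field $\kappa$ is an $(n,d)$-field. Let $F$ be a finitely generated extension of its fraction field with $\dim A+\trdeg(F/A)=d+1$. Then $p(F)\leq2^n$ or $F$ is $n$-effective. In either case $p(F)\leq2^n+1$.
\end{thm}

\begin{proof}
Let $V$ be the set of valuations $v$ on $F$ dominating $A$ with $p(F^v)>2^n$. Consider $v\in V$. By Hensel's Lemma, either $Fv$ is real with $p(Fv)>2^n$, or $2^n\leq s(Fv)<\infty$. By $(i)$ and \eqref{E:Pf}, $Fv$ is therefore not of the form $E$ or $E(X)$ for an extension $E/\kappa$ with $\trdeg(E/\kappa)<d$. By \eqref{E:Abh}, we get that $\trdeg(Fv/\kappa)=d$.

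By resolution of singularities \cite[Theorem 1.1]{Tem08}, there is a regular proper $A$-scheme $\mathcal X$ with function field $F$. Let $x$ be the centre of $v$ on $\mathcal X$. We have $\dim\OO_{\mathcal X,x}+\trdeg(\kappa(x)/\kappa)\leq d+1$, and so $\trdeg(Fv/\kappa(x))=\dim\OO_{\mathcal X,x}-1$, again by \eqref{E:Abh}. If $\dim\OO_{\mathcal X,x}\geq2$, then this implies by \cite[Proposition 3]{Abh56} that $Fv$ is a rational function field in one variable over an extension of $\kappa(x)$, which was excluded. So $x$ is one of the finitely many points of the closed fibre that have codimension $1$ in $\mathcal X$, and $\OO_v=\OO_{\mathcal X,x}$.

Thus $V$ is a finite set of valuations with value group $\zz$. Their residue fields are $n$-effective, by $(ii)$ and Proposition~\ref{P:BZ}~$(a)$. By \eqref{E:Abh} we have $\rk(F/A)\leq d+1$. Hence Theorem~\ref{T:lgp}~$(b)$ shows that $p(F)\leq2^n$ if $V=\emptyset$, and that Proposition~\ref{P:BZ}~$(c)$ applies otherwise.
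\end{proof}

\begin{cor}\label{C:Laurent}
If $K$ is an $(n,d)$-field, then so is $K\ps t$.
\end{cor}

\begin{proof}
Condition \eqref{E:cond} passes to $K\ps t$, by \eqref{E:Pf} and Hensel's Lemma. Set $A=K[\![t]\!]$. Theorem~\ref{T:effective} gives $(ii)$. Let $E/K\ps t$ be nonreal of transcendence degree less than $d$. By \eqref{E:Abh}, we have $\rk(E/A)\leq d$, and the residue fields of the valuations dominating $A$ are nonreal of transcendence degree less than $d$ over $K$. So $(i)$ follows from Theorem~\ref{T:lgp}~$(a)$.
\end{proof}

\begin{cor}\label{C:final}
Let $K$ be a field satisfying \eqref{E:cond} such that $p(E)\leq2^n$ for all finite extensions $E/K(X_1,\dots,X_d)$. Let $r\in\nat$ and let $F$ be a finite extension of $K\ps{t_1}\dots\ps{t_r}\ps{X_0,\dots,X_d}$. Then $p(F)\leq2^n+1$.
\end{cor}

\begin{proof}
In positive characteristic $p(F)\leq3$. In characteristic $0$, we have $p(E(X))=s(E)+1$ and $s(E(X))=s(E)$ for nonreal $E$, so the hypothesis implies that $K$ is an $(n,d)$-field. By Corollary~\ref{C:Laurent}, so is $K'=K\ps{t_1}\dots\ps{t_r}$. Now apply Theorem~\ref{T:effective} to $A=K'[\![X_0,\dots,X_d]\!]$.
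\end{proof}

This proves Theorem~\ref{T:A} for $n\geq2$. For $n=1$ its hypotheses force $d=1$, and it is contained in \cite[Theorem 1.2]{BZ}.

\begin{ex}\label{E:final}
Let $F$ be a finite extension of $K\ps{t_1}\dots\ps{t_r}\ps{X_0,\dots,X_d}$.
\begin{enumerate}[$(i)$]
\item If $K$ has transcendence degree $e\geq0$ over $\rr$, then $p(F)\leq2^{d+e}+1$, by Theorem~\ref{T:A} and \cite[Theorem 1]{Pfi67}.
\item If $K$ has transcendence degree $e$ over $\qq$ and $d+e\geq2$, then $p(F)\leq2^{d+e+1}+1$. Here the hypothesis of Theorem~\ref{T:A} holds for $n=d+e+1$, by \cite{CTJ91} and \cite[Corollary 0.7]{Jan16}.
\end{enumerate}
\end{ex}

\begin{rem}
For $A=\rr[\![t_1,t_2]\!]$ and $d=n=2$, Theorem~\ref{T:effective} shows that every function field in one variable $F/\rr\ps{t_1,t_2}$ with $p(F)>4$ is $2$-effective. Since $p(\rr\ps{t_1,t_2}(X))\leq4$ by \cite{Hu15}, this gives a positive answer also to the question at the end of \cite{BZ}.
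\end{rem}

\section{A linear bound}\label{S:real}

In this section, let $(A,\mfm)$ be any henselian local $\rr$-algebra with residue field $\rr$, and let $F$ be a field containing $A$. For $j\in\nat$, let $R_j$ be the coordinate ring over $A$ of $(\pp^1\setminus\{\pm i\})^j$. The $\rr$-homomorphisms $R_j\to\rr$ form the torus $\TT^j=\pp^1(\rr)^j$. We call an element \emph{positive} if it is positive on $\TT^j$. If $c\in R_j$ is positive and $B$ is a finite $R_j[c^{-1}]$-algebra, we denote by $\Theta(B)$ the set of $\rr$-homomorphisms $B\to\cc$ lying over $\TT^j$. It is a compact semialgebraic set with finite fibres over $\TT^j$.

\begin{lem}\label{L:SW}
Let $c\in R_j$ be positive, $R=R_j[c^{-1}]$, and $B$ a finite $R$-algebra.
\begin{enumerate}[$(a)$]
\item Every continuous function $\Theta(B)\to\cc$ that commutes with complex conjugation is a uniform limit of elements of $B$.
\item Assume that $B$ is locally free and that some open and closed subset of $\Theta(B)$ meets each fibre in exactly one point, which is real and reduced. Let $\varphi:R\to F$ be an $A$-homomorphism. Then there is a positive $g\in R_j$ with $0\neq-\varphi(g)\in\Nm_{M/F}(M)\cdot F^2$, where $M=F\otimes_RB$.
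\end{enumerate}
\end{lem}

\begin{proof}
$(a)$ On each fibre, the function agrees with an element of $B$, by the Chinese Remainder Theorem. This element approximates it on the nearby fibres. We combine finitely many such elements by a partition of unity on $\TT^j$, which we approximate by elements of $R_j$ using the Stone--Weierstrass Theorem.

$(b)$ Choose $\xi\in B$ close to $-1$ on the given subset and close to $1$ on its complement. Then $-\Nm_{B/R}(\xi)$ is positive. Adding a small real number to $\xi$, we achieve that $\varphi(\Nm_{B/R}(\xi))\neq0$. Now take $g=-c^{2k}\Nm_{B/R}(\xi)$ with large $k$.
\end{proof}

The algebras $B$ in the next proof parametrise factorisations of a polynomial, and the distinguished subset is given by the Fej\'er--Riesz factorisation.

\begin{prop}\label{P:arch}
Let $d\in\nat^+$ and let $\varphi:R_d\to F$ be an $A$-homomorphism.
\begin{enumerate}[$(a)$]
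\item If $h\in R_d$ is positive, then $\varphi(h)\in\sos{2d}F$.
\item Let $P\in R_d[X]$ be monic and such that, at each point of $\TT^d$, all its roots have positive real part. Then any root $u\in F$ of $\varphi(P)$ lies in $\sos{2d+1}F$.
\end{enumerate}
\end{prop}

\begin{proof}
$(a)$ We use induction on $d$ and may assume that $\varphi(h)\neq0$. In terms of the last coordinate $Y$, we have $h=H/(1+Y^2)^e$ with $H\in R_{d-1}[Y]$ of degree $2e$. The leading coefficient $c$ of $H$ is the value of $h$ at $Y=\infty$, so it is positive. After a rotation of the last factor $\pp^1$, we have $\varphi(c)\neq0$.

Let $B$ be the universal $R_{d-1}[c^{-1}]$-algebra with an element $\gamma$ and a monic polynomial $Q\in(B\otimes_\rr\cc)[Y]$ of degree $e$ such that $c=\gamma^2$ and $H=cQ\overline Q$. It is finite, because the coefficients of a monic factor of $c^{-1}H$ are integral. It is given by $2e+1$ equations in $2e+1$ unknowns, so it is locally free \cite[Tag 00SW]{Sta}. At each point of $\TT^{d-1}$, the polynomial $H$ has no real root. Hence the conditions that $\gamma>0$ and that all roots of $Q$ have positive imaginary part define an open and closed subset of $\Theta(B)$, consisting of one real point in each fibre. This point is reduced, as $Q$ and $\overline Q$ are coprime there.

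Note that $h$ is a sum of two squares in $R_d\otimes_{R_{d-1}}B$. If $d=1$, then Hensel's Lemma gives an $A$-homomorphism $B\to A$, whereby $\varphi(h)\in\sos2F$. If $d\geq2$, then Lemmas \ref{L:SW} and \ref{L:norm} give a positive $g\in R_{d-1}$ with $\varphi(h)\in\sos2F+\varphi(g)\cdot\sos2F$. By the induction hypothesis, this set is contained in $\sos{2d}F$.

$(b)$ By the Gauss--Lucas Theorem, the condition on the roots passes to the nonconstant derivatives of $P$. So we may assume that $u$ is a nonzero simple root. Let $e=\deg P$, and let $B$ be the universal $R_d$-algebra with a monic $Q\in B[X]$ of degree $e$ such that $P(X^2)=(-1)^eQ(X)Q(-X)$. As in $(a)$, it satisfies the hypotheses of Lemma~\ref{L:SW}~$(b)$; the subset is now given by requiring all roots of $Q$ to have positive real part. Writing $Q=Q_0(X^2)+XQ_1(X^2)$, we have $\pm P=Q_0^2-XQ_1^2$. In each residue field of $F\otimes_{R_d}B$ we have $Q_1(u)\neq0$, because $u$ is a simple root, so $u$ is a square there. Lemmas \ref{L:SW} and \ref{L:norm} give a positive $g\in R_d$ with $u\in F^2+\varphi(g)F^2$, and we conclude by $(a)$.
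\end{proof}

\begin{lem}\label{L:pencils}
Let $d\in\nat^+$. There are forms $\alpha_1,\beta_1,\dots,\alpha_d,\beta_d\in\rr[X_0,\dots,X_d]$ of degree $d$ such that the subscheme of $\pp^d\times(\pp^1)^d$ given by $s_j\alpha_j+t_j\beta_j=0$ for $1\leq j\leq d$ is finite and flat over $(\pp^1)^d$. Here $(s_j:t_j)$ are the coordinates on the $j$th factor $\pp^1$.
\end{lem}

\begin{proof}
If $d$ complex forms of degree $d$ have infinitely many common zeros in $\pp^d$, then one of them vanishes on a positive-dimensional component of the zero set of its predecessors. This imposes at least $d+1$ linear conditions on that form, so such $d$-tuples form a set of codimension at least $d+1$. As $(\pp^1)^d$ has dimension $d$, a general choice of the $\alpha_j$ and $\beta_j$ gives a subscheme with finite fibres. It is proper and locally a relative complete intersection, hence finite and flat.
\end{proof}

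\begin{thm}\label{T:linear}
Let $d\in\nat^+$ be such that $\trdeg(Fv/\rr)\leq d$ for every valuation $v$ on $F$ dominating $A$. Then $p(F)\leq4d+2$.
\end{thm}

\begin{proof}
We may assume that $s(F)>d$. Let $f=a_0^2+\dots+a_l^2\in F^\times$ with $l\geq d$, and let $a=(a_0:\dots:a_l)$. Every point in the closed fibre of the closure of $a$ in $\pp^l_A$ is the centre of a valuation dominating $A$, so this fibre has dimension at most $d$. After a real orthogonal change of coordinates, $X_0,\dots,X_d$ have no common zero on it. By Nakayama's Lemma, for each $j>d$ there is then a form in $A[X_0,\dots,X_d,X_j]$ which is monic in $X_j$ and vanishes at $a$. These forms and the equations from Lemma~\ref{L:pencils} define a subscheme $\Spec B$ of $\pp^l_{R_d}$, where $B$ is finite and locally free over $R_d$. As $-1\notin F^2$, the point $a$ lifts to an $A$-homomorphism $\varphi:B\to F$.

The invertible $B$-module $L$ given by $\OO(1)$ is generated by $X_0,\dots,X_d$. Choose $c_0,\dots,c_d\in L^{-1}$ with $\sum_jc_jX_j=1$ and set
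$$g=(X_0^2+\dots+X_l^2)(c_0^2+\dots+c_d^2)\in B\,.$$
Then $\varphi(g)=fc$ with $c\in\sos{d+1}F$, and $c\neq0$ because $s(F)>d$. The compact semialgebraic set $Z=\{\sigma\in\Theta(B)\mid\mathsf{Re}\,\sigma(g)\leq0\}$ has dimension at most $d$ and contains no real point. So the imaginary parts of finitely many generators of the $A$-algebra $B$ have no common zero on $Z$. For dimension reasons, the same holds for $d+1$ general real linear combinations $h_0,\dots,h_d$ of these generators. For large $k\in\nat$, the function $g+k^2\sum_j(\mathsf{Im}\,h_j)^2$ therefore has positive real part on $\Theta(B)$. By Lemma~\ref{L:SW}~$(a)$, we can approximate the functions $ik\,\mathsf{Im}\,h_j$ by elements $b_j\in B$ such that
$$u=g-(b_0^2+\dots+b_d^2)$$
has positive real part on $\Theta(B)$. Proposition~\ref{P:arch}~$(b)$, applied to the characteristic polynomial of $u$ over $R_d$, gives that $\varphi(u)\in\sos{2d+1}F$. Hence $fc\in\sos{3d+2}F$, and $f\in\sos{3d+2}F\cdot\sos{d+1}F\subseteq\sos{4d+2}F$.
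\end{proof}

\begin{cor}\label{C:linear}
Let $d\in\nat^+$, $r\in\nat$ and $K=\rr\ps{t_1}\dots\ps{t_r}$. Then $p(F)\leq4d+2$ for every finite extension $F/K\ps{X_0,\dots,X_d}$.
\end{cor}

\begin{proof}
Let $\OO$ be the henselian valuation ring of $K$ with residue field $\rr$, and let $\mathfrak n$ be the maximal ideal of $K[\![X_0,\dots,X_d]\!]$. Then $A=\OO+\mathfrak n$ is a henselian local $\rr$-algebra with residue field $\rr$. Let $v$ be a valuation on $F$ dominating $A$, and let $w$ be its coarsening with $\OO_w=K\OO_v$. As $\mathfrak n$ is a $K$-vector space contained in $\mfm_v$, the valuation $w$ dominates $K[\![X_0,\dots,X_d]\!]$. Hence $\trdeg(Fv/\rr)\leq\trdeg(Fw/K)\leq d$, by \eqref{E:Abh}, and Theorem~\ref{T:linear} applies.
\end{proof}

\begin{qu}
Does Theorem~\ref{T:A} hold without the lower bound on $2^n$? Can $4d+2$ be replaced by $2d+1$ in Theorem~\ref{T:B}?
\end{qu}

\end{document}
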